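\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Car}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Jac}{Jac}

\title{Distribution of Wildly Ramified Galois Extensions}
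\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every finite group $G$ and every global function field of characteristic $p$, we show that the number of Galois $G$-algebras with discriminant norm at most $X$ is $X^{a_p(G)+o(1)}$. The exponent is given by the dimensions of families of local extensions, and depends only on $p$ and $G$. This proves the upper bound in the weak Malle conjecture over function fields, with its exponent corrected for wild ramification, for all groups and all constant fields. Field extensions attain the bound whenever the commutator subgroup of $G$ is a $p$-group.
\end{abstract}

\section{Main results}

Let $F$ be a global function field of characteristic $p$ with constant field $\F_q$ and absolute Galois group $\Gamma_F$. Let $G\ne1$ be a finite group, and $\chi$ the character of a faithful complex representation of $G$. A continuous homomorphism $\rho:\Gamma_F\to G$ defines a Galois $G$-algebra over $F$, which is a field exactly when $\rho$ is surjective. Write $\mathfrak f(\rho)$ for the Artin conductor of $\chi\circ\rho$. We study
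\[
H(F,G,\chi;X)=|\{\rho\in\Hom(\Gamma_F,G):\|\mathfrak f(\rho)\|\le X\}|
\]
and the function $H^*(F,G,\chi;X)$ that counts only the surjective $\rho$. If $\chi$ is a permutation character, then $\mathfrak f(\rho)$ is the discriminant of the associated \'etale algebra.

The growth of these functions is governed by a local invariant. For a power $Q$ of $p$, let $N_n(Q)$ be the number of homomorphisms $\rho:\Gamma_{\F_Q((t))}\to G$ for which $\chi\circ\rho$ has conductor exponent $n$. Put
\[
d_n=\limsup_{Q\to\infty}\frac{\log N_n(Q)}{\log Q},
\qquad
a_p(G,\chi)=\sup_{n\ge1}\frac{1+d_n}{n}.
\]
By Lemma~\ref{langweil}, $d_n$ is a nonnegative integer or $-\infty$, and $0<a_p(G,\chi)<\infty$. One should think of $d_n$ as the number of parameters of a local extension with exponent $n$. The additional $1$ accounts for the position of the ramified place.

\begin{theorem}\label{main}
For every global function field $F$ of characteristic $p$, every finite group $G\neq1$ and every faithful character $\chi$, we have
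\[
H(F,G,\chi;X)=X^{a_p(G,\chi)+o(1)}\qquad(X\to\infty).
\]
\end{theorem}

In particular, $H^*(F,G,\chi;X)\ll_\eps X^{a_p(G,\chi)+\eps}$. This bound is sharp for the following groups.

\begin{theorem}\label{fields}
Assume one of the following.
\begin{itemize}
\item[(a)] The commutator subgroup of $G$ is a $p$-group.
\item[(b)] There is a normal $p$-subgroup $P\ne1$ with $a_p(P,\chi)=a_p(G,\chi)$, and $G/P$ is a Galois group over $F$.
\end{itemize}
Then $H^*(F,G,\chi;X)=X^{a_p(G,\chi)+o(1)}$.
\end{theorem}

Case (a) contains all abelian groups, all $p$-groups, all inertia groups in characteristic $p$, and all finite groups of triangular matrices in characteristic $p$. The upper bound in Theorem~\ref{main} rests on one local and one global estimate.

\begin{theorem}\label{local}
For every $\eps>0$ we have $N_n(Q)\ll_\eps Q^{d_n+\eps n}$, uniformly in $n\geq 1$ and $Q$.
\end{theorem}

\begin{theorem}\label{multiplicity}
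Let $\Sigma$ be a finite set of places of $F$. For $v\in\Sigma$, let $\rho_v:\Gamma_{F_v}\to G$ be ramified with conductor exponent $n_v$, and put $X=\prod_{v\in\Sigma}\|v\|^{n_v}$. The number of $\rho:\Gamma_F\to G$ that are unramified outside $\Sigma$ and conjugate to $\rho_v$ at each $v\in\Sigma$ is $O_{F,G,\chi,\eps}(X^\eps)$.
\end{theorem}

Section~2 compares these theorems with the Malle conjecture and with earlier work, and Section~3 fixes notation. Theorems~\ref{local} and~\ref{multiplicity} are proved in Sections~4 and~5. In Section~6 we construct extensions with one prescribed completion and little other ramification. Section~7 deduces Theorems~\ref{main} and~\ref{fields}. The appendix contains a counting theorem for polynomial equations over $\F_q[t]$, which Section~5 needs.

\section{Consequences for the Malle conjecture}

Let $Z(F,G;X)$ be the number of Galois field extensions of $F$ with group $G$ and discriminant norm at most $X$. Write $a_p(G)$ for $a_p(G,\chi)$ when $\chi$ is the regular character.

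\begin{cor}\label{disc}
We have $Z(F,G;X)\ll_\eps X^{a_p(G)+\eps}$ for all $F$ and $G$. If the commutator subgroup of $G$ is a $p$-group, then $Z(F,G;X)=X^{a_p(G)+o(1)}$.
\end{cor}

\begin{proof}
For the regular character, $H^*=|\Aut G|\cdot Z$ by the conductor-discriminant formula.
\end{proof}

Malle \cite{Malle} predicted the exponent $a(G)=\ell/((\ell-1)|G|)$ over number fields, where $\ell$ is the least prime divisor of $|G|$. Wright \cite{Wright} had proved this for abelian groups over global fields whose characteristic does not divide $|G|$. Lagemann \cite{L1} showed that the formula fails for most elementary abelian $p$-groups in characteristic $p$. He asked for the constants in an extended conjecture
\[
Z(F,G;X)\sim c(F,G)\,X^{a(F,G)}(\log X)^{b(F,G)-1},
\]
and suggested that $a(F,G)$ might depend on $F$ only through $p$. Darda and Yasuda \cite{DY} have since proposed a general conjecture whose exponent is expressed by dimensions of spaces of local torsors, as constructed in \cite{TY}. The definition of $a_p(G,\chi)$ follows their prediction. Theorem~\ref{main} answers the question about the exponent, and confirms Lagemann's suggestion, for Galois algebras with any group.

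If $p\nmid|G|$, then $N_n(Q)$ is bounded and $a_p(G)=a(G)$. Over $\F_q(t)$ with $q$ large in terms of $G$, sharper results are known in this case, by Ellenberg, Tran and Westerland \cite{ETW} and by Landesman and Levy \cite{LL}. Our bound needs no condition on $q$.

For $p\mid|G|$, the earlier global results concern mainly abelian $p$-groups \cite{L1,L2,Potthast,Gundlach,DY2}. Gundlach and Seguin \cite{GS1,GS2} treat $p$-groups of nilpotency class two, ordered by the last ramification jump. They also show that their exact local-global principle fails for discriminants. For certain groups with both tame and wild ramification, local counts are given in \cite{KM,TavY,Seguin}, and \cite{Seguin} announces global results for $C_p\rtimes C_{p-1}$.

Mixed ramification can break Malle's formula even when all abelian subgroups have prime order or are trivial.

\begin{prop}
Let $p=7$ and let $G=C_7\rtimes C_3$ be nonabelian. Then $Z(F,G;X)=X^{1/13+o(1)}$, whereas $a(G)=1/14$.
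\end{prop}

\begin{proof}
Inertia group $C_3$ gives $n=14$ and no parameters. Inertia group $C_7$ with jump $j$ gives $n=18(j+1)$ and at most $j$ parameters. An extension with inertia group $G$ and lower jump $j$ has $n=20+6j$. It is defined over a tame cubic extension $\F_Q((u))$, with $u^3/t$ constant, by $y^7-y=\sum c_iu^{-i}$, where $0<i\le j$ and $i\equiv j\pmod3$. So there are at most $(j+2)/3$ parameters, and exactly one for $j=1$. The ratio $(j+5)/(60+18j)$ is largest at $j=1$. Hence $a_7(G)=1/13$, and Corollary~\ref{disc} applies.
\end{proof}

We do not determine $b(F,G)$ or $c(F,G)$, and we do not show that the supremum defining $a_p(G,\chi)$ is attained. We also leave open whether Theorem~\ref{fields} holds for every $G$. That statement would solve the inverse Galois problem over $F$.

\section{Notations and preliminaries}

All homomorphisms from Galois groups are continuous. We put $K=\F_q(t)$ and $|x|=q^{\deg x}$, with completion $K_\infty$. For a power $Q$ of $p$, let $K_Q=\F_Q((t))$, with valuation $\ord$ and valuation ring $\cO_Q$ of volume $1$.

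Let $E/K_Q$ be a Galois $D$-algebra, where $D\le G$, and suppose that its ring of integers is $\cO_Q[y]$. Put $i_\sigma=\ord N_{E/K_Q}(\sigma y-y)$. The conductor exponent $n$ and the discriminant exponent $\delta$ of $E$ are
\begin{equation}\label{artin}
n=\frac1{|D|}\sum_{\sigma\ne1}(\chi(1)-\chi(\sigma))\,i_\sigma,
\qquad
\delta=\sum_{\sigma\ne1}i_\sigma;
\end{equation}
see \cite[Chapters IV and VI]{Serre}. A generator $y$ exists if $E$ is a field. Since $\chi$ is faithful, $n$ and $\delta$ are always bounded by constant multiples of each other.

We use reduction theory over $\F_q[t]$ in the following form. For an ultrametric norm on $K_\infty^n$, every submodule of $\F_q[t]^n$ has an \emph{orthogonal} basis $(u_l)$, that is, one with $\|\sum c_lu_l\|=\max|c_l|\,\|u_l\|$ for all $c_l\in K_\infty$.

The Hasse derivatives on $K$ are denoted by $D^{(j)}$, so that $D^{(j)}t^i=\binom ijt^{i-j}$. The Cartier operator $\Car$ on the differentials of a function field commutes with separable extensions and satisfies $\Car(f^p\omega)=f\,\Car\omega$ and $(\Res\Car\omega)^p=\Res\omega$. A differential fixed by $\Car$ has at most simple poles. For a matrix $A$, we write $A^{(p)}$ for the matrix of $p$-th powers of its entries.

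\section{Local extensions with given conductor}

Let $D\le G$ have order $r$. Let $\cX_D$ be the $\F_p$-scheme of tuples $x=(f,(\phi_\sigma)_{\sigma\in D})$, where $f=Z^r+c_1Z^{r-1}+\dots+c_r$ and $\deg\phi_\sigma<r$, subject to two conditions. The maps $Z\mapsto\phi_\sigma$ define an action of $D$ on the polynomial ring modulo $f$, and the resultants $h_\sigma$ of $f$ and $\phi_\sigma-Z$ are invertible for $\sigma\ne1$. Thus $\cX_D$ parametrises Galois $D$-algebras with a generator, and $c=(c_i):\cX_D\to\A^r$ is \'etale. We give $\cX_D(K_Q)$ the measure $|dc_1\cdots dc_r|$.

Let $\cP^D_{n,\delta}(Q)\subset\cX_D(K_Q)$ be the open set where $f$ is integral, $\cO_Q[Z]/(f)$ is the maximal order, and the exponents are $n$ and $\delta$. Let $N^D_{n,\delta}(Q)$ count the homomorphisms $\Gamma_{K_Q}\to D$ with these exponents. Maximality means that $f$ lies in the square of no maximal ideal of $\cO_Q[Z]$ containing $t$. It is therefore a constructible condition on $f$ modulo $t^2$, unaffected by enlarging $\F_Q$.

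The first lemma is the computation behind Serre's mass formula \cite{mass}.

\begin{lemma}\label{mass}
With constants depending only on $D$, we have $\vol\cP^D_{n,\delta}(Q)\ll Q^{-\delta}N^D_{n,\delta}(Q)$, and the reverse inequality holds for $Q\ge2r^2$. For every $Q$, the number of surjections counted by $N^D_{n,\delta}(Q)$ is $\ll Q^{\delta+r}\vol\cP^D_{n,\delta}(Q)$.
\end{lemma}

\begin{proof}
Let $E$ be one of the algebras, and give its maximal order $\cO_E$ volume $1$. At a generator $y$ of $\cO_E$, the Jacobian of the characteristic polynomial map is the product of the Vandermonde determinant of $y$ and the determinant of the conjugates of an integral basis. It has absolute value $Q^{-\delta}$. Hence $E$ contributes $Q^{-\delta}$ times the volume of its set of generators, up to a bounded factor.

Being a generator depends only on $y$ modulo $t$. So this volume is at least $Q^{-r}$ if $E$ is a field. In general, the generators modulo $t$ are the points where $\det(1,y,\dots,y^{r-1})\ne0$. This polynomial has degree less than $r^2$. It is nonzero, because $\cO_E/t$ becomes a product of rings $\overline\F_Q[u]/(u^e)$ over $\overline\F_Q$. So the volume is at least $1-r^2/Q$.
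\end{proof}

\begin{lemma}\label{langweil}
Suppose that $N_n$ is not identically zero. Then $d_n$ is an integer with $0\le d_n\ll n$. We have $N_n(Q)\ll_nQ^{d_n}$ for all $Q$, and $N_n(Q)\gg_nQ^{d_n}$ for all powers $Q$ of a suitable $Q_0=Q_0(n)$.
\end{lemma}

\begin{proof}
Take $D=G$, fix one of the finitely many possible $\delta$, and put $M=r(\delta+1)$. Let $f$ define a maximal order with discriminant exponent $\delta$. Suppose that integral polynomials $\phi_\sigma$ satisfy the equations for an action modulo $t^M$. The difference of two roots of $f$ has valuation at most $\delta/2$. By Krasner's lemma, each $\phi_\sigma$ is congruent modulo $t^{\delta+1}$ to a unique root of $f$ in $\cO_Q[Z]/(f)$. By uniqueness, these roots define an action.

By \eqref{artin}, membership in $c(\cP^G_{n,\delta}(Q))$ therefore depends only on $f$ modulo $t^M$. Moreover, the admissible residues form the image of $W(\F_Q)$ under a morphism $W\to\A^{rM}$ of $\F_p$-schemes of finite type that does not depend on $Q$. Let $d$ be the dimension of the image of $W$. The number of admissible residues is $O(Q^d)$. It is $\gg Q^d$ for the powers of some $Q_0$, by the Lang--Weil estimate on a subvariety of dimension $d$ that is quasi-finite over $\A^{rM}$. Lemma~\ref{mass} gives both estimates and the integrality of $d_n$.

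The volumes are bounded, so $d_n\ll n$. Finally, $d_n\ge0$ because enlarging $\F_Q$ preserves the conductor exponent.
\end{proof}

\begin{cor}\label{subgroup}
The number $a_p(G,\chi)$ is the maximum of $a_p(D,\chi)$ over the subgroups $D\neq1$ whose commutator subgroup is a $p$-group.
\end{cor}

\begin{proof}
By Lemma~\ref{langweil}, we may compute $d_n$ using only those $Q$ that are congruent to $1$ modulo the prime-to-$p$ part of $|G|$. For these $Q$, the image of $\Gamma_{K_Q}$ in $G$ is abelian modulo wild inertia.
\end{proof}

To prove Theorem~\ref{local}, we find a box of nearly maximal volume in $\cP^D_{n,\delta}(Q)$ that persists over all extensions of $\F_Q$. The coordinates of the box nearly maximise a logarithmic Jacobian. This choice is suggested by Temkin's K\"ahler seminorm \cite{Temkin}.

\begin{proof}[\textbf{Proof of Theorem~\ref{local}}]
Suppose the theorem is false. By Lemma~\ref{langweil}, there is a sequence of pairs $(Q,n)=(Q_k,n_k)$ with $n\to\infty$ and $N_n(Q)> Q^{d_n+\eps n}$. Sort the homomorphisms by their image and by $\delta$, and pass to a subsequence. Lemma~\ref{mass} gives a fixed $D$ and sets $\cP_k=\cP^D_{n,\delta}(Q)$ such that the following limits are finite and satisfy
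\begin{equation}\label{alpha}
\alpha:=\lim\frac{\log_Q\vol\cP_k}{n}\ \ge\ \lim\frac{d_n-\delta}{n}+\eps.
\end{equation}

\emph{Step 1: a valued field.}
Call $T\subset\bigsqcup_k\cP_k$ small if $T\cap\cP_k$ has outer volume $o(\vol\cP_k)$. Choose an ultrafilter on $\bigsqcup_k\cP_k$ containing no small set; ``almost all points'' will refer to it. Attach the field $K_{Q_k}$ to each point of $\cP_k$, and let $\cL$ be the ultraproduct of these fields. There is a tautological point $x\in\cX_D(\cL)$. For $h\in\cL$, let $\nu(h)\in[-\infty,\infty]$ be the limit of $\ord(h)/n$ along the ultrafilter.

For a nonzero $h\in\F_p[t,c]$, the set $\{c\in\cO_Q^r:\ord h(c)\ge M\}$ has volume at most $CQ^{C-M/C}$, where $C$ depends only on $h$. This follows by induction on $r$: either the leading coefficient in $c_r$ has valuation at least $M/2$, or $c_r$ is close to a root. Taking $M$ to be a large multiple of $n$, we see that $\nu(h(c))$ is finite.

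Hence $c_1,\dots,c_r$ are algebraically independent over $\F_p(t)$. The field $L=\F_p(t,x)$ is finite and separable over $\F_p(t,c)$, and $\nu$ is a real valuation on $L$ with $\nu(t)=0$.

\emph{Step 2: coordinates.}
For $g\in(L^\times)^r$, put $\Jac(g)=\det(g_i^{-1}\partial g_i/\partial c_j)$. Suppose $\Jac(g)\ne0$. Choose a finitely generated ring $R\subset L$ that contains $t$, $g_i^{\pm1}$, $\Jac(g)^{\pm1}$, $h_\sigma^{\pm1}$ and the coordinates of $x$, and that is \'etale over both $\F_p[t,c]$ and $\F_p[t,g]$. Almost all points define $\F_p[t]$-homomorphisms $R\to K_Q$. On the manifold of such homomorphisms, $c$ and $g$ are local isomorphisms with fibres of bounded size, and
\begin{equation}\label{change}
|dc_1\cdots dc_r|=Q^{\ord\Jac(g)}\left|\frac{dg_1}{g_1}\cdots\frac{dg_r}{g_r}\right|.
\end{equation}
For any $\eta>0$, almost all points satisfy $\ord g_i=O(n)$ and $\ord\Jac(g)\le(\nu(\Jac g)+\eta)n$. These points have volume $\ll n^rQ^{(\nu(\Jac g)+\eta)n}$ in $\cP_k$, and do not form a small set. It follows that $\nu(\Jac g)\ge\alpha$.

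Now fix $\eta>0$, and choose $g$ with $\nu(\Jac g)$ within $\eta$ of its infimum. Put $g_0=t$. Then $g_0,\dots,g_r$ is a $p$-basis of $L$. Let $\theta_i=g_i\,\partial/\partial g_i$. We claim that
\begin{equation}\label{theta}
\nu(\theta_ih)\ge\nu(h)-\eta\qquad(h\in L^\times,\ 0\le i\le r).
\end{equation}
For $i\ge1$, replacing $g_i$ by $h$ multiplies $\Jac(g)$ by $\theta_ih/h$, which proves the claim. For $i=0$, use the derivation $\theta=t\,d/dt$ of $\cL$. It does not decrease $\nu$, and $\theta h=\theta_0h+\sum_{i\ge1}(\theta g_i/g_i)\,\theta_ih$.

\emph{Step 3: Taylor coefficients.}
Write $h=\sum_\mu g^\mu h_\mu^p$, with multi-indices $0\le\mu_i<p$ for $0\le i\le r$. The terms are simultaneous eigenvectors of the $\theta_i$. Each is obtained from $h$ by applying a polynomial in the $\theta_i$ over $\F_p$ of degree at most $(p-1)(r+1)$. By \eqref{theta}, each term has valuation at least $\nu(h)-(p-1)(r+1)\eta$. By iteration, each term of
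\[
h=\sum_{0\le\mu_i<p^e}g^\mu h_\mu^{p^e}
\]
has valuation at least $\nu(h)-(p^e-1)(r+1)\eta$.

Let $L\to L[[s_1,\dots,s_r]]$, $h\mapsto\sum_\omega h_{[\omega]}s^\omega$, be the Taylor homomorphism with $t\mapsto t$ and $g_i\mapsto g_i(1+s_i)$. For $\omega\neq0$, choose $e$ with $|\omega|<p^e\le p|\omega|$. Then $h_{[\omega]}$ is an $\F_p$-linear combination of the terms above. With $\eta'=p(r+1)\eta$, we obtain
\begin{equation}\label{taylor}
\nu(h_{[\omega]})\ge\nu(h)-\eta'|\omega|.
\end{equation}

\emph{Step 4: the box.}
Write $R=\F_p[t,g][y_1,\dots,y_l]/(E_1,\dots,E_l)$ with $\det(\partial E/\partial y)$ invertible. We may assume that the $y_i$ are nonzero in $R$ and include $\Jac(g)$, the $h_\sigma$ and the nonzero coordinates of $x$. Let $y^{j}(s)$ be the Taylor polynomial of $y$ of degree $j$. The polynomials $E(t,g(1+s),y^j(s))$ have no terms of degree at most $j$. By \eqref{taylor}, their coefficients at $s^\omega$ have valuation at least $-C-\eta'|\omega|$, with $C$ independent of $j$.

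Fix a large $j$ and specialise to almost any point. Let $Q'$ be any power of $Q$, and let $s\in K_{Q'}^r$ satisfy $\ord s_i\ge3\eta'n$. Then
\[
\ord E(t,g(1+s),y^j(s))\ge(\eta'j-C)n,
\qquad
\ord(y^j_i(s)-y_i)\ge\ord y_i+\eta'n.
\]
The same expansion shows that $\det(\partial E/\partial y)$ has the same valuation at this approximate solution as at $s=0$. That valuation is $O(n)$, independently of $j$. If $j$ is large enough, Hensel's lemma therefore gives an exact solution $\tilde y$ over $K_{Q'}$ with $\ord(\tilde y_i-y_i)\ge\ord y_i+\eta'n$.

The resulting point of $\cX_D(K_{Q'})$ has the same $f$ modulo $t^2$ and the same $\ord h_\sigma$ as the original point. By \eqref{artin}, it lies in $\cP^D_{n,\delta}(Q')$. The valuation of $\Jac(g)$ is unchanged as well. Formula \eqref{change} and Lemmas~\ref{mass} and~\ref{langweil} now give
\[
(Q')^{\ord\Jac(g)-r\lceil3\eta'n\rceil}\ \ll\ \vol\cP^D_{n,\delta}(Q')\ \ll_n\ (Q')^{d_n-\delta}.
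\]
Let $Q'\to\infty$, compare exponents, divide by $n$, and pass to the limit along the ultrafilter. We get $\alpha-3r\eta'\le\lim(d_n-\delta)/n$. For small $\eta$, this contradicts \eqref{alpha}.
\end{proof}

\section{Global extensions with given ramified completions}

We describe an \'etale algebra by the matrix of its Frobenius map. Since $p$-th powers have derivative zero, the resulting equations have small tangent spaces.

\begin{prop}\label{algebras}
Fix $n$. Consider a family of pairwise nonisomorphic \'etale $K$-algebras of degree $n$ whose discriminants have degree at most $m$. Suppose that they ramify at the same places and have isomorphic completions at each of these places. Then the family has at most $q^{o(m)}$ members, uniformly as $m\to\infty$.
\end{prop}

\begin{proof}
Let $E$ be a member. Vector bundles on the projective line split. So the integral closure of $\F_q[t]$ in $E$ has a basis $e$, written as a column, such that $T^{-1}e$ is a basis of the integral closure of $\F_q[1/t]$, where $T=\operatorname{diag}(t^{a_i})$. Here $a_i\ge0$ and $2\sum a_i\le m$. At the cost of a factor $(m+1)^n$, we assume that $T$ is the same for all members. Call such a basis adapted, and define $A$ by $e^{(p)}=Ae$. Then
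\[
A\in M_n(\F_q[t]),\qquad A':=T^{-p}AT\in M_n(\F_q[1/t]).
\]
Both matrices have degree $O(m)$, and $A$ is invertible at each unramified finite place.

Let $\mathcal E$ be the algebra of all $\xi\in M_n(\F_q[t])$ with $T^{-1}\xi T\in M_n(\F_q[1/t])$, and put $\tau=\dim\mathcal E$. This algebra is block triangular with constant diagonal blocks, so it has at least $q^{\tau-n^2}$ units. Hence $E$ has at least that many adapted bases.

The solutions of $y^{(p)}=Ay$ in a separable closure form an $\F_p$-space of dimension $n$, spanned by the conjugates of $e$. So $A$ determines the splitting field of $E$, and comes from only $O(1)$ pairs $(E,e)$. It thus suffices to show that at most $q^{\tau+o(m)}$ matrices $A$ occur.

Fix one of them, $A_0$, and put $f=\det A_0$. Let $A$ be any of them. At each ramified finite place $u$, the isomorphism of completions gives $g_u\in\GL_n(\cO_u)$ with $g_u^{(p)}A=A_0g_u$. In particular, $A$ is invertible at every finite place not dividing $f$. Choose $g\in M_n(\F_q[t])$ with $\deg g<\deg f$ and $g\equiv g_u\pmod f$ at each $u\mid f$. At these places $g^{(p)}\equiv g_u^{(p)}\pmod{f^p}$, so $A_0^{-1}g^{(p)}A\equiv g\pmod f$. At the other finite places, $A_0^{-1}g^{(p)}A$ is integral. Therefore
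\begin{equation}\label{system}
g^{(p)}A=A_0(g+fh)
\end{equation}
for some $h\in M_n(\F_q[t])$ of degree $O(m)$. The same argument over $\F_q[1/t]$ gives an equation of this form for $A'$, with matrices $g',h'$.

After multiplication by powers of $t$, these two equations form a system in $(A,g,h,g',h')$ to which Theorem~\ref{count} applies, with $O(m)$ in place of $m$. Its degree bounds include $\deg g<\deg f$ and the analogous bound for $g'$.

Consider a tangent vector $(\dot A,\dot g,\dot h,\dot g',\dot h')$ within the degree bounds, at one of the solutions just constructed. Differentiating \eqref{system} gives $g^{(p)}\dot A=A_0(\dot g+f\dot h)$, and hence
\[
A^{-1}\dot A=(g+fh)^{-1}(\dot g+f\dot h).
\]
The right side is integral at the places dividing $f$. The left side is integral at the other finite places. Together with the same argument for $A'$, this shows that $A^{-1}\dot A\in\mathcal E$. Also, $\dot A$ determines $\dot g,\dot h,\dot g',\dot h'$ by division with remainder. So the tangent space has dimension at most $\tau$, and Theorem~\ref{count} gives the required bound.
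\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{multiplicity}}]
Regard $F$ as a finite separable extension of $K$. The Galois algebra of $\rho$ is an \'etale $K$-algebra $E$ of fixed degree. Its discriminant has degree at most $m$, where $m\asymp1+\log X$. Each $E$ comes from $O(1)$ homomorphisms, because $\rho$ factors through the splitting field of $E$.

The places of $K$ that ramify in $E$ are those below $\Sigma$ and those ramified in $F$. Their total degree is $O(m)$, so there are $o(m)$ of them. At each one, the completion of $E$ has $O(1)$ possible isomorphism types, since $\rho$ is prescribed or unramified at every place above it. Apply Proposition~\ref{algebras} to each of the $q^{o(m)}$ combinations.
\end{proof}

\section{Global extensions with one prescribed completion}

In this section, $v$ is a place of $F$ of large degree $N$, and all homomorphisms at $v$ have bounded discriminant exponent. Implied constants are independent of $v$ and of these homomorphisms. We call a homomorphism from $\Gamma_F$ to a fixed finite group \emph{concentrated at $v$} if it ramifies at $O(1)$ places, all with discriminant exponent $O(1)$, and these places, apart from $v$, have degree $O(N/\log N)$. The field that it cuts out then has genus $O(N)$.

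\begin{lemma}\label{abelian}
Let $A$ be abelian of order prime to $p$. Every $\psi_v:\Gamma_{F_v}\to A$ is the restriction of a surjection $\Gamma_F\to A$ concentrated at $v$.
\end{lemma}

\begin{proof}
Let $\Sigma$ consist of $v$ and $|A|$ fixed places. At the fixed places, prescribe unramified homomorphisms whose Frobenius images exhaust $A$. It suffices to realise the prescribed homomorphisms on $\Sigma$ for each cyclic factor $\Z/c\Z$ of $A$.

Let $Y$ be the group of classes in $F^\times/F^{\times c}$ whose valuations outside $\Sigma$ are divisible by $c$. It has bounded order. By the Grunwald--Wang theorem, which has no exceptional case in positive characteristic \cite[Chapter IX]{NSW}, each $y\ne1$ in $Y$ fails to be a $c$-th power at some place outside $\Sigma$. The field $F(\mu_c,y^{1/c})$ has bounded degree and genus $O(N)$. By the effective Chebotarev theorem \cite[Proposition 6.4.8]{FJ}, the place can be chosen of degree $O(\log N)$. Let $W$ consist of one such place for each $y\neq1$.

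In the id\`ele group $\A_F^\times$, consider
\[
I=\prod_{u\in\Sigma}F_u^\times\times\prod_{u\in W}\{1\}\times\prod_{u\notin\Sigma\cup W}\cO_u^\times.
\]
By the choice of $W$, the compact group $I/I^c$ embeds in $\A_F^\times/F^\times\A_F^{\times c}$. Take the character of $I/I^c$ that is the prescribed one on $\Sigma$ and is trivial on the other factors. It extends to the larger group. Class field theory gives a homomorphism unramified outside $\Sigma\cup W$. It is tame, so its discriminant exponents are bounded.
\end{proof}

Now let $V$ be an elementary abelian normal $p$-subgroup of a fixed finite group $G$. For a field $E$ of characteristic $p$, let $\wp$ act on $V\otimes_{\F_p}E$ by $e\otimes y\mapsto e\otimes(y^p-y)$. The next lemma makes Witt's solution of the embedding problem \cite{Witt} quantitative.

\begin{lemma}\label{locallift}
A homomorphism $\Gamma_{K_Q}\to G/V$ with discriminant exponent $\delta$ lifts to $G$, with discriminant exponent bounded in terms of $G$ and $\delta$ only.
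\end{lemma}

\begin{proof}
Let $E$ be the field that it cuts out, with group $D$. We have $t^\delta\in\Tr\cO_E$, so $t^\delta$ kills $H^i(D,V\otimes\cO_E)$ for $i>0$. A normalised $2$-cocycle of the group extension is therefore a coboundary $\partial b$, where $b$ has values in $V\otimes t^{-\delta}\cO_E$. The $1$-cocycle $\wp b$ equals $\partial y$ for some $y\in V\otimes t^{-(p+1)\delta}\cO_E$. Solve $\wp z=y$ over a separable closure. Then $b-\partial z$ has values in $V$ and splits the $2$-cocycle on $\Gamma_{K_Q}$. The resulting lift factors through $E(z)$, whose discriminant exponent is bounded.
\end{proof}

The obstruction to prescribing local lifts globally lies in a space of differentials fixed by $\Car$. That space is small.

\begin{lemma}\label{cartier}
Let $L/F$ be separable of bounded degree, with genus $O(N)$. Let $\Sigma$ be a set of places of $F$ of total degree $O(N)$. The group $\cW$ of differentials of $L$ that are fixed by $\Car$ and have poles only above $\Sigma$ satisfies $\log|\cW|=O(N/\log N)$.
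\end{lemma}

\begin{proof}
Fix a nonconstant $t\in F$. For $k\ge1$, the additive map
\[
\cW^k\to\Omega_L,\qquad(\omega_0,\dots,\omega_{k-1})\mapsto\sum_it^{ip^k}\omega_i
\]
is injective. Indeed, if the sum vanishes, applying powers of $\Car$ gives $\sum_i(t^{p^j})^i\omega_i=0$ for $1\le j\le k$. This is a Vandermonde system.

Elements of $\cW$ have at most simple poles. So the poles of all differentials in the image are bounded by one divisor of degree $O(N+kp^k)$. By Riemann--Roch, $k\log|\cW|=O(N+kp^k)$. Take $k=\lfloor\frac12\log_pN\rfloor$.
\end{proof}

\begin{prop}\label{lift}
Let $P$ be a normal $p$-subgroup of $G$, and let $\rho_v:\Gamma_{F_v}\to G$. Let $\bar\rho:\Gamma_F\to G/P$ be a surjection concentrated at $v$, whose restriction at $v$ is conjugate to $\rho_v$ modulo $P$. Then $\bar\rho$ lifts to a surjection $\rho:\Gamma_F\to G$ that is concentrated at $v$ and conjugate to $\rho_v$ at $v$.
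\end{prop}

\begin{proof}
By induction along a chief series, we may assume that $P=V$ is a minimal normal subgroup. It is then elementary abelian. Let $L$ be the field cut out by $\bar\rho$. Let $\Sigma$ consist of $v$, the places ramified in $L$, and one further place $w_0$ of bounded degree. Since $H^2(F,V)=0$ in characteristic $p$, there is some lift $\rho'$ of $\bar\rho$.

Put $M=(V\otimes L)^{\Gamma_F}$ and $M_u=M\otimes_FF_u$. The Artin--Schreier sequence gives $H^1(F,V)=M/\wp M$ and $H^1(F_u,V)=M_u/\wp M_u$. The subgroup $\wp M_u$ is open. If $u$ is unramified in $L$, let $\cM_u\subset M_u$ be the lattice of elements with integral coordinates. Its elements give unramified classes. For a uniformiser $\pi_u$, the elements of $\pi_u^{-1}\cM_u\setminus\cM_u$ give ramified classes with bounded discriminant exponent.

Choose a local lift of $\bar\rho$ at every place, as follows.
\begin{itemize}
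\item At $v$, take a conjugate of $\rho_v$.
\item At the other places ramified in $L$, use Lemma~\ref{locallift}.
\item At $w_0$, twist an unramified lift by an element of $\pi_{w_0}^{-1}\cM_{w_0}\setminus\cM_{w_0}$.
\item Outside $\Sigma$, take unramified lifts, almost all equal to the restriction of $\rho'$.
\end{itemize}
These lifts differ from $\rho'$ by classes represented by elements $y_u\in M_u$, almost all zero.

Let $\cW$ be as in Lemma~\ref{cartier}. Each of its nonzero elements has $O(N)$ zeros. Hence there is a place $w\notin\Sigma$ of degree $O(N/\log N)$ above which no nonzero element of $\cW$ vanishes. Put
\[
\Lambda=\prod_{u\in\Sigma}\wp M_u\times\pi_w^{-1}\cM_w\times\prod_{u\notin\Sigma\cup\{w\}}\cM_u.
\]
We claim that $M+\Lambda=M\otimes_F\A_F$.

As $M+\Lambda$ is open, it suffices to show that a character vanishing on it is trivial. By residue duality, such a character has the form $y\mapsto\sum_u\Tr\Res_u\langle y_u,\omega\rangle$, with traces to $\F_p$ and with
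\[
\omega\in\Hom_F(M,\Omega_F)=(V^\vee\otimes\Omega_L)^{\Gamma_F}.
\]
The coordinates of $\omega$ are regular away from $\Sigma$ and vanish above $w$. For $y\in M_v$, we also have
\[
0=\Tr\Res_v\langle\wp y,\omega\rangle=\Tr\Res_v\langle y,\Car\omega-\omega\rangle.
\]
So $\Car\omega=\omega$, and the coordinates of $\omega$ lie in $\cW$. By the choice of $w$, they are zero. This proves the claim.

Choose $y\in M$ with $(y-y_u)_u\in\Lambda$, and twist $\rho'$ by its class. The resulting lift $\rho$ is conjugate to the chosen local lifts on $\Sigma$. It has bounded discriminant exponent at $w$ and is unramified elsewhere. So it is concentrated at $v$.

The image of $\rho$ maps onto $G/V$, so its intersection with the abelian group $V$ is normal in $G$. This intersection contains the nontrivial inertia group at $w_0$. It therefore equals $V$, and $\rho$ is surjective.
\end{proof}

\section{Distribution of conductors}

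We first prove the upper bound common to both main theorems. Put $a=a_p(G,\chi)$.

\begin{prop}\label{upper}
The Dirichlet series $\sum_{\rho}\|\mathfrak f(\rho)\|^{-s}$, taken over $\Hom(\Gamma_F,G)$, converges for $s>a$. In particular, $H(F,G,\chi;X)\le X^{a+o(1)}$.
\end{prop}

\begin{proof}
Write $s=a+3\eps$. By Theorem~\ref{multiplicity}, the series is bounded by a constant times
\[
\prod_v\Big(1+\sum_{n\ge1}N_n(\|v\|)\,\|v\|^{-(a+2\eps)n}\Big).
\]
Theorem~\ref{local} and the inequality $d_n\le an-1$ give $N_n(Q)\ll Q^{(a+\eps)n-1}$. So the factor at $v$ is $1+O(\|v\|^{-1-\eps})$, and the product converges.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{fields}}]
In case (a), the Sylow $p$-subgroup $P$ is normal and $G/P$ is abelian. Fix $n\ge1$ with $d_n\ge0$, and let $N$ run through the large multiples of a suitable integer. There are $\gg q^N/N$ places $v$ of degree $N$. By Lemma~\ref{langweil}, each has $\gg q^{Nd_n}$ conjugacy classes of homomorphisms $\rho_v$ with conductor exponent $n$.

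By Lemma~\ref{abelian} and Proposition~\ref{lift}, each pair $(v,\rho_v)$ is realised by a surjection $\rho$ concentrated at $v$. Its conductor has degree $nN+o(N)$. It determines the pair, because $v$ is its only ramified place of degree $N$. We obtain $\gg q^{(1+d_n)N}/N$ surjections with $\|\mathfrak f(\rho)\|\le q^{nN+o(N)}$. The admissible $N$ have bounded gaps, so
\[
\liminf_{X\to\infty}\frac{\log H^*(F,G,\chi;X)}{\log X}\ge\frac{1+d_n}{n}.
\]
Take the supremum over $n$, and combine this with Proposition~\ref{upper}.

In case (b), fix a surjection $\bar\rho:\Gamma_F\to G/P$. For $N$ in a suitable progression, $\gg q^N/N$ places of degree $N$ split completely in its field. Use these places, the homomorphisms $\rho_v$ with values in $P$, and Proposition~\ref{lift}. The same count gives the lower bound $a_p(P,\chi)=a$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{main}}]
The upper bound is Proposition~\ref{upper}. By Corollary~\ref{subgroup}, some $D\le G$ satisfies hypothesis (a) of Theorem~\ref{fields} and has $a_p(D,\chi)=a$. Then $H(F,G,\chi;X)\ge H^*(F,D,\chi;X)=X^{a+o(1)}$.
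\end{proof}

\appendix
\section{Counting theorem for polynomial solutions}

Fix $q$ and an integer $\Delta\geq1$. Let $\Phi$ be a system of at most $\Delta$ polynomials in $\F_q[t][x_1,\dots,x_n]$, where $n\le\Delta$. Assume that they have degree at most $\Delta$ in $x$ and at most $m$ in $t$. Let $J=\partial\Phi/\partial x$. For integers $l_i$ with $|l_i|\le m$, put
\[
B=\{x\in\F_q[t]^n:\deg x_i\le l_i\}.
\]
All estimates are uniform in $\Phi$ and the $l_i$.

\begin{theorem}\label{count}
For $\tau\ge0$, the number of $x\in B$ with $\Phi(x)=0$ and $\dim_{\F_q}\{u\in B:J(x)u=0\}\le\tau$ is at most $q^{\tau+o(m)}$, uniformly in $\tau$.
\end{theorem}

B\'ezout's inequality gives $q^\tau C^m$; see \cite{BBCL} for a recent use of that argument. This does not suffice for fixed $q$. We use an interpolation determinant, as in \cite{BP}, formed from differential polynomials. The gain comes from the fact that a typical differential monomial of large weight has many factors. This mechanism appears in Demailly's work on jet differentials \cite{Demailly}. The idea of using it for counting is taken from the interpolation with hidden derivatives of Brakensiek, Chen, Putterman, Zhang and Zheng \cite{BCPZZ}.

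\begin{prop}\label{gap}
Fix $0<\gamma<1$. Let $S$ be the set of solutions $x\in B$ such that $J(x)u\ne0$ for all nonzero $u\in\F_q[t]^n$ with $\deg u_i\le l_i+\gamma m$. Then $|S|\le q^{o(m)}$.
\end{prop}

\begin{proof}
\emph{Step 1: small linear forms.}
Let $x\in S$. Give $K_\infty^n$ the norm
\[
\|u\|=\max\big(\max_iq^{-l_i}|u_i|,\ q^m|J(x)u|\big).
\]
Every nonzero $u\in\F_q[t]^n$ has $\|u\|>q^{\gamma m}$. Let $U\in\GL_n(\F_q[t])$ have orthogonal columns. Their norms do not exceed the largest norm of a standard basis vector, so $\deg U=O(m)$. The rows of $U^{-1}$ are linear forms of norm at most $q^{-\gamma m}$.

Extend these forms, without increasing their norms, along the isometric embedding $u\mapsto((t^{-l_i}u_i)_i,t^mJ(x)u)$. We obtain a matrix $b$ over $K_\infty$ with $|b|\le q^m$ and
\begin{equation}\label{smallform}
|(U^{-1}-bJ(x))_{ki}|\le q^{-l_i-\gamma m}.
\end{equation}
After truncating its entries, we may assume that $t^{Cm}b$ is polynomial, for a fixed integer $C$. Let $z$ be the list of entries of $x$, $U$ and $t^{Cm}b$. These are polynomials of degree at most $C_1m$. For $j\ge1$, put
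\[
\Omega_j=U^{-1}D^{(j)}x,\qquad\xi_j=(U^{-1}-bJ(x))D^{(j)}x.
\]
Then $\Omega_j\in\F_q[t]^n$, while $|\xi_j|\le q^{-\gamma m}$ by \eqref{smallform}.

Apply $D^{(j)}$ to $\Phi(x)=0$, and substitute $D^{(i)}x=U\Omega_i$. This shows that each entry of $\xi_j-\Omega_j$ is a linear combination of terms
\begin{equation}\label{lower}
(\text{monomial of degree}\le\Delta+1\text{ in }z)\cdot\Omega_{j_1,i_1}\cdots\Omega_{j_k,i_k},
\qquad \sum_\mu j_\mu\le j,\quad j_\mu<j.
\end{equation}
The coefficients lie in $K$ and do not depend on $x$.

\emph{Step 2: a generic solution.}
Suppose the proposition is false. Then there are $\beta_0>0$ and, for infinitely many $m$, systems with $|S|=|S_m|\ge q^{\beta_0m}$. We may fix the numbers of variables and equations. Choose an ultrafilter on $\bigsqcup_mS_m$ containing no set $T$ with $|T\cap S_m|=o(q^{\beta_0m})$.

Let $\cL$ be the corresponding ultrapower of $K$. Let $\cK\subset\cL$ be the subfield represented by functions that depend only on $m$. Both fields carry the $D^{(j)}$ and have $p$-basis $t$, so $\cL/\cK$ is separable. We regard the entries of $x,z,\Omega_j,\xi_j$ as elements of $\cL$. Let $e_j$ be the transcendence degree of $\cK(D^{(i)}x:i<j)$ over $\cK$. Put $\beta=\inf e_Q/Q$, over the powers $Q$ of $p$. We claim that
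\begin{equation}\label{density}
\beta\ge\beta_0,\qquad e_j=\beta j+o(j).
\end{equation}

Write $x=\sum_{i<Q}t^iX_i$, where the entries of the $X_i$ are $Q$-th powers. Let $X$ be the list of these entries. On the field $\cL^Q$, the operators $\partial^{(k)}=D^{(kQ)}$ satisfy the Leibniz rule, and the other $D^{(j)}$ vanish. The entries of the $D^{(j)}x$ with $kQ\le j<(k+1)Q$ span the same $\cK$-space as those of $\partial^{(k)}X$.

Choose among the $X$ a separating transcendence basis $\zeta$ of $\cK^Q(X)/\cK^Q$. It has $e_Q$ elements. Each entry of $X$ is a simple root of a polynomial over $\cK^Q[\zeta]$. So on some set of the ultrafilter, $\zeta$ and $m$ determine $x$ up to boundedly many choices. On $S_m$, each entry of $\zeta$ takes at most $q^{m/Q+1}$ values. This proves $e_Q/Q\ge\beta_0$.

Let $\sigma\ne0$ be the product of the derivatives of these polynomials at their roots. Apply $\partial^{(k)}$ to the equations, and solve for $\partial^{(k)}X$. By induction on $k\geq1$, each entry of $\partial^{(k)}X$ is a $\cK$-linear combination of terms
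\begin{equation}\label{prolong}
(\text{monomial of degree}\le C_Q(2k-1)\text{ in }X,\sigma^{-1})\cdot\partial^{(k_1)}\zeta_{i_1}\cdots\partial^{(k_h)}\zeta_{i_h},
\quad k_\mu\ge1,\ \sum_\mu k_\mu\le k.
\end{equation}
In particular, $e_{(k+1)Q}-e_{kQ}\le e_Q$, and so $\limsup e_j/j\le\beta$. Conversely, fix $Q$ with $e_Q/Q\le\beta+\eta$. For $j\geq Q$, let $Q'$ be a power of $p$ in $[j,pj]$. Then
\[
e_j\ge e_{Q'}-(\beta+\eta)(Q'-j)-e_Q\ge\beta j-\eta pj-e_Q.
\]
This proves \eqref{density}.

\emph{Step 3: two weights.}
Put $\kappa=\Delta+2$, and let $H\ge1$ be an integer. Give each entry of $z$ weight $1$. Give each entry of $\Omega_j$ one of the weights
\[
w_1(j)=4\kappa j,\qquad w_2(j)=\max(2\kappa j,\,4\kappa(j-H))-\kappa.
\]
For $i=1,2$, choose a monomial order refining $w_i$ on the formal monomials in the entries of $z$ and of the $\Omega_j$. Let $\cS_i$ be the set of monomials whose value in $\cL$ is not a $\cK$-linear combination of values of smaller monomials.

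Every divisor of an element of $\cS_i$ lies in $\cS_i$. The elements of weight at most $W$ give a basis of the span of all monomials of weight at most $W$. Hence, for $s>0$, the convergent sum
\[
\mathcal Z_i=\sum_{M\in\cS_i}e^{-sw_i(M)}
\]
is the maximum of $\sum e^{-sw_i(M)}$ over all sets of monomials with linearly independent values.

Fix $0<\theta<1/2$, and put $\lambda=H/\theta$ and $s=1/(4\kappa\lambda)$. We shall estimate $\log\mathcal Z_2-\log\mathcal Z_1$ in two ways as $H\to\infty$.

\emph{Step 4: the determinant.}
The function $w_2(j)+\kappa$ is convex, vanishes at $0$, and grows by at least $2\kappa$ at each step. So every term in \eqref{lower} has $w_2$-weight less than $w_2(j)$.

Let $M_1<\dots<M_R$ be the elements of $\cS_2$ of weight at most $W$. Let $\tilde M_i$ arise from $M_i$ by replacing $\Omega$ with $\xi$. Then $\tilde M_i-M_i$ is a $\cK$-linear combination of $M_1,\dots,M_{i-1}$. These relations hold pointwise on some set $T$ of the ultrafilter.

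For some $m$, the $M_i$ are linearly independent as $K$-valued functions on $T\cap S_m$. Otherwise, choosing a relation for each $m$ would give a relation over $\cK$. So there are points $P_1,\dots,P_R\in T\cap S_m$ with
\[
0\ne\det(M_i(P_k))=\det(\tilde M_i(P_k)).
\]
The first determinant is a polynomial, so it has absolute value at least $1$. Estimating the second gives
\[
\gamma\sum_i\deg_\Omega M_i\le C_1\sum_i\deg_zM_i.
\]

Multiply by $e^{-sW}-e^{-s(W+1)}$ and sum over $W\geq0$. Let $\mathbf E$ denote the mean over $\cS_2$ with probabilities $e^{-sw_2(M)}/\mathcal Z_2$. We obtain $\gamma\,\mathbf E\deg_\Omega\le C_1\mathbf E\deg_z$. Since $\cS_2$ is closed under divisors, a given entry of $z$ has exponent at least $k$ with probability at most $e^{-sk}$. Its mean exponent is therefore at most $1/s$. So $\mathbf E\deg_\Omega\le C_2\lambda$, where $C_2$ is independent of $\theta$ and $H$.

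We have $0\le s(w_1(j)-w_2(j))\le2\theta$. The maximality of $\mathcal Z_1$ and Jensen's inequality give
\begin{equation}\label{first}
\log\mathcal Z_1\ge\log\mathcal Z_2+\log\mathbf E\,e^{-s(w_1-w_2)}\ge\log\mathcal Z_2-2C_2\theta\lambda.
\end{equation}

\emph{Step 5: counting monomials.}
Fix $Q$. Let $\Pi(W)$ count the monomials in the entries of the $\partial^{(k)}\zeta$, $k\ge1$, of weight at most $W$, where $\partial^{(k)}\zeta$ has weight $4\kappa kQ$. By \eqref{prolong}, the span of the monomials of $w_1$-weight at most $W$ has dimension at most $(W+2)^{O_Q(1)}\Pi(W)$.

Put $\varphi(y)=-\log(1-e^{-y})$. This function is decreasing and convex, and $\int_0^\infty\varphi=\pi^2/6$. For $0<\eta<1$, the generating function of the monomials gives
\[
\log \Pi(W)\le(1-\eta)sW+e_Q\sum_{k\ge1}\varphi\Big(\frac{(1-\eta)kQ}{\lambda}\Big)
\le(1-\eta)sW+\frac{e_Q}{Q}\cdot\frac{\pi^2\lambda}{6(1-\eta)}.
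\]
Sum over $W$ with the factor $e^{-sW}$. The polynomial factor in $W$ contributes only $O_{Q,\eta}(\log\lambda)$ to $\log\mathcal Z_1$. As $Q$ and $\eta$ are arbitrary,
\begin{equation}\label{second}
\log\mathcal Z_1\le\beta\lambda\,\pi^2/6+o(\lambda).
\end{equation}

On the other hand, $\cK(z,\Omega_1,\dots,\Omega_j)=\cK(z,D^{(1)}x,\dots,D^{(j)}x)$. By \eqref{density}, a greedy choice gives an algebraically independent set $\mathcal B$ of entries of the $\Omega_j$, of which $\beta j+o(j)$ have order at most $j$. The monomials in $\mathcal B$ are linearly independent, so
\[
\log\mathcal Z_2\ge\sum_{\Omega_{j,i}\in\mathcal B}\varphi(sw_2(j)).
\]
We always have $sw_2(j)\le j/\lambda$. For $j\ge2\theta\lambda$, we have $sw_2(j)\le j/\lambda-\theta$, and convexity gives $\varphi(sw_2(j))\ge\varphi(j/\lambda)-\theta\varphi'(j/\lambda)$. Passing to Riemann integrals, we find
\begin{equation}\label{third}
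\log\mathcal Z_2\ge\beta\lambda\big(\pi^2/6+\theta\,\varphi(2\theta)\big)-o(\lambda).
\end{equation}

Together, \eqref{first}, \eqref{second} and \eqref{third} give $\beta\,\varphi(2\theta)\le2C_2$. This is false for small $\theta$, because $\beta>0$ and $\varphi(2\theta)\ge\log(1/(2\theta))$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{count}}]
For a solution $x$ to be counted, choose an orthogonal basis $u_1,\dots,u_e$ of $\ker J(x)\cap\F_q[t]^n$ for the norm $\max_iq^{-l_i}|u_i|$. Write $\|u_h\|=q^{-\mu_h}$ with $m\ge\mu_1\ge\dots\ge\mu_e$, and put $k_h=\max(0,\mu_h+1)$. The tangent space has dimension $\sum k_h\le\tau$.

The module is saturated, so the vectors $u_h(0)$ are linearly independent. We can therefore choose distinct coordinates $\iota(1),\dots,\iota(e)$ such that all leading principal minors of $(u_{h,\iota(h')}(0))_{h,h'}$ are nonzero. At the cost of a factor polynomial in $m$, fix $e$, $\iota$ and the $k_h$. Put $r_{\iota(h)}=k_h$, and $r_i=0$ for the other coordinates.

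No nonzero $u\in B\cap\ker J(x)$ has its $i$-th coordinate divisible by $t^{r_i}$ for all $i$. To see this, write $u=\sum c_hu_h$ with $\deg c_h<k_h$. Let $j$ be the least order of vanishing of a $c_h$ at $t=0$. The indices with $k_h>j$ form an initial segment, which contains all $h$ with $c_h\neq0$. For $h'$ in this segment, the coefficient of $t^j$ in the coordinate $\iota(h')$ of $u$ vanishes. This contradicts the nonvanishing of the corresponding minor.

Fix $0<\gamma<1$ and put $g=\lceil\gamma m\rceil$. Sort the solutions by the residues $x_i^0$ of $x_i$ modulo $t^{r_i+g}$. There are at most $q^{\tau+ng}$ classes. In each class, substitute $x_i=x_i^0+t^{r_i+g}x_i'$. The new system has degree $O(m)$ in $t$, and its degree bounds are $l_i'=l_i-r_i-g$.

A nonzero vector $u'$ in the kernel of its Jacobian with $\deg u_i'\le l_i'+g$ would give the vector $(t^{r_i}u_i')_i$, which we have just excluded. Hence Proposition~\ref{gap} applies, with $O(m)$ in place of $m$ and a constant multiple of $\gamma$ in place of $\gamma$. Each class has at most $q^{o(m)}$ members. The total is at most $q^{\tau+n\gamma m+o(m)}$, and $\gamma$ is arbitrary.
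\end{proof}

\end{document}
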